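\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage{amsfonts,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Mcal{\mathcal{M}}
\newcommand\Ecal{\mathcal{E}}
\newcommand\Ncal{\mathcal{N}}
\newcommand\pr{\mathrm{pr}}
\newcommand\dv{\operatorname{div}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\thispagestyle{empty}

\begin{center}
{\bf\Large Minimal surfaces with the area growth\\[1mm] of fewer than three planes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

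\medskip

\begin{quote}
{\small
\noindent{\bf Abstract}\ \
Let $M$ be a connected, properly immersed minimal surface in $\R^3$ whose area in the ball of radius $R$ is asymptotic to $\Theta\pi R^2$ with $\Theta<3$. We prove that $M$ is a plane, a catenoid, or one of Scherk's singly periodic surfaces. No assumption is made on the topology, the curvature, the symmetries, or the ends of $M$. This confirms the Scherk uniqueness conjecture of Meeks, which Meeks and Wolf proved for surfaces with an infinite symmetry group.

\smallskip
\noindent{\bf Keywords}\ \ Minimal surface, area growth, Scherk surface, catenoid, tangent cone at infinity, Alexandrov reflection.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\ \ 53A10, 49Q05, 49Q20.
}
\end{quote}

\section{Introduction and main results}\label{sec:intro}

\noindent
The {\em area growth} of a properly immersed minimal surface $M$ in $\R^3$ is the number
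\[
\Theta(M)=\lim_{R\to\infty}\frac{{\rm Area}(M\cap B_R)}{\pi R^2}\in[1,+\infty],
\]
where $B_R$ is the ball of radius $R$ about the origin and area is counted with multiplicity. By the monotonicity formula the limit exists, and it bounds the area ratio of $M$ in every ball. It equals $1$ only for planes. Two kinds of connected surfaces with $\Theta=2$ have been known since 1835: the catenoid, and Scherk's singly periodic surfaces. We shall prove that there are no others.

Surfaces are without boundary unless otherwise stated. We write $(x,y,z)$ for the coordinates of $\R^3$, call the $z$-direction vertical, and denote by $D_r$ the disc of radius $r$ about the origin of the $(x,y)$-plane.

\begin{definition}\label{de:def}
(a) Given $\theta\in(0,\pi/2)$, put $G=e^{i\varphi}$ and
\begin{equation}\label{eq:omega}
\omega_0=\frac{4G\,dG}{G^4-2\cos(2\theta)\,G^2+1}=\frac{-i\,d\varphi}{\sin^2\varphi-\sin^2\theta}.
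\end{equation}
A {\em Scherk surface} is a surface similar to the one with Weierstrass representation
\[
(dx,dy,dz)=\big(\re\omega_0,\ \im(\cos\varphi\,\omega_0),\ \im(\sin\varphi\,\omega_0)\big).
\]
The latter is embedded, has infinite genus, is periodic in $x$, and stays at bounded distance from the two planes $z=\pm y\tan\theta$.

(b) We denote by $\Mcal$ the class of properly embedded, possibly disconnected minimal surfaces with $\Theta\le 2$.

(c) A {\em pair of planes} is the sum, as varifolds, of two planes with a common point. It is a {\em double plane} if they coincide. For $a>0$ we set $C_a=\{z=\pm ay\}$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{th:main}
Let $M$ be a connected, properly immersed minimal surface in $\R^3$ with $\Theta(M)<3$. Then $M$ is a plane, a catenoid, or a Scherk surface.
\end{theorem}

The constant $3$ is optimal, as Costa's surface shows. Since area bounds pass to blow-up limits, the theorem also identifies the ways in which minimal surfaces can degenerate at low density, without any bound on the genus or the index.

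\begin{corollary}\label{co:blowup}
Let $\Sigma_n$ be closed minimal surfaces in a closed Riemannian three-manifold, converging as varifolds to a limit whose density is less than $3$ at every point. Assume that the maximum norm of their second fundamental forms tends to infinity. After rescaling by this maximum about a point where it is attained, a subsequence converges smoothly to a catenoid or a Scherk surface.
\end{corollary}

The analytic part of the proof of Theorem \ref{th:main} is the next result. It says that an area bound alone forces the surface to be asymptotically symmetric.

\begin{theorem}\label{th:asym}
Let $M\in\Mcal$ be connected and nonflat. After a rigid motion, one of the following holds.
\begin{enumerate}[(i)]
\item For every $\epsilon>0$ we have $|z|=O(R^\epsilon)$ on $M\cap B_R$. There are radii $r_k\to\infty$ such that, over a neighborhood of $\partial D_{r_k}$, the surface consists of two graphs whose mean height on $\partial D_{r_k}$ tends uniformly to $0$.
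\item There are numbers $a,C>0$ and Lipschitz functions $f_1,f_2$ on $\R^2$, with $|f_i|=O(R^{3/4})$ on $D_R$, such that outside the set
\[
\Ncal=\big\{|y|+|z|\le C(1+|x|)^{3/4}\big\}
\]
the surface is the union of the graphs $z=ay+f_1$ and $z=-ay+f_2$. For every $\delta>0$, the functions $\nabla f_1$, $\nabla f_2$ and $f_1+f_2$ tend to $0$ at infinity in the region $|y|\ge\delta|x|$. The same holds with $y$ and $z$ interchanged and $1/a$ in place of $a$.
\end{enumerate}
\end{theorem}

Without a bound on the area, minimal surfaces are extremely flexible. Alarc\'on and L\'opez \cite{AL} showed that a generic conformal minimal immersion of any open Riemann surface has infinite area in every ball, and even proper minimal surfaces can have very rapid area growth \cite{CMM}. Theorem \ref{th:main} describes the opposite end of the scale. It was conjectured by Meeks; see \cite{MW} and the Scherk uniqueness conjecture in the list of open problems in \cite{MP}. For surfaces of finite total curvature it follows from Schoen's characterization of the catenoid \cite{Schoen}. Meeks and Wolf \cite{MW} proved it for surfaces with an infinite symmetry group, using Teichm\"uller theory and a deformation to small angles. As far as we know, even the uniqueness of the tangent cone at infinity was open in general; a conditional result is due to Gallagher \cite{Gallagher}. For area-minimizing surfaces of quadratic area growth in $\R^4$, see \cite{EFM}.

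The proof has three main steps. First, we show that near two crossing planes the normal component along the axis decays at almost the same rate as on a Scherk surface. The estimate is uniform as the angle between the planes tends to zero, and this gives Theorem \ref{th:asym}. The blow-up arguments here borrow from Almgren \cite{Almgren} and from Simon's work on cylindrical tangent cones \cite{Simon}. Second, we make the symmetry exact by Alexandrov reflection, in the form used in \cite{Schoen,KKS}, together with a tilting argument modeled on the Bernstein--Hopf theorem \cite{Hopf}. Third, we classify the symmetric surfaces. In case {\em (i)} we show that necks repel each other, using the coordinates of Traizet's correspondence \cite{Traizet}. In case {\em (ii)} we subtract from $M$ a Scherk surface parametrized by the Gauss map of $M$, as in the theory of minimal h\'erissons \cite{RT}, and find a maximum principle for the difference. The classification theorems of \cite{Schoen,MW} are not used.

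\section{Proof of Theorem \ref{th:asym}}\label{sec:asym}

\noindent
We denote by $\mu$ the area measure of a surface, by $N=(N_x,N_y,N_z)$ its unit normal, and by $N_h=(N_x,N_y)$ the horizontal part of $N$. The vertical projection is $\pr$, and $m(b)$ is the number of points of the surface over $b\in\R^2$. The symbol $\lesssim$ means an inequality up to a constant factor. We pass to subsequences without further mention.

For $\xi\in\R^2$ put
\[
W(\xi)=\sqrt{1+|\xi|^2},\qquad T(\xi)=\xi/W(\xi),\qquad J(\xi)=W(\xi)e_y-\xi_yT(\xi).
\]
On a graph $z=u(x,y)$, the fields $T(\nabla u)$ and $J(\nabla u)$ are the densities of the flux in the directions $e_z$ and $e_y$. On any minimal surface $z$ is harmonic, $|\nabla z|=|N_h|$, and
\begin{equation}\label{eq:lap}
\Delta_M\phi=\Delta\phi-D^2\phi(N_h,N_h)\qquad\text{for }\phi=\phi(x,y).
\end{equation}
If $M\in\Mcal$ satisfies $|z|\le H\lesssim r$ over a disc of radius $2r$, then Caccioppoli's inequality over the concentric disc of radius $r$ reads
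\begin{equation}\label{eq:cacc}
\int|N_h|^2\,d\mu\lesssim H^2.
\end{equation}

\begin{claim}\label{cl:compact}
{\rm (a)} A connected, nonflat, properly immersed minimal surface with $\Theta<3$ lies in $\Mcal$, and its tangent cones at infinity are pairs of planes.

{\rm (b)} Every sequence in $\Mcal$ has a subsequence converging either smoothly, with multiplicity one, to a possibly empty member of $\Mcal$, or as varifolds to a pair of planes.
\end{claim}

\begin{proof}
Limits of minimal surfaces with locally bounded area are stationary integral varifolds, and they are cycles modulo $2$ by \cite{White}. Consider such a limit which is a cone of density less than $3$. Its link is a geodesic net \cite{AA}. Counted with multiplicity, the number of edges at each vertex is even and less than six. Two or four unit vectors in a plane that add up to zero form opposite pairs. Hence the link consists of one or two great circles.

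In (a) this gives $\Theta=2$. A double point would have density $2$ and make the surface a cone, so there is none. In (b), a limit having a point of density $2$ is a cone, and so it is a pair of planes. Otherwise the limit has density $1$ everywhere and Allard's theorem \cite{Allard} applies.
\end{proof}

\subsection{Surfaces near a double plane}
Let $D\subset\R^2$ be a disc. In this subsection $M_n\in\Mcal$ converges to the double plane $\{z=0\}$, and $|z|\lesssim H_n$ on $M_n\cap(D\times(-1,1))$, where $H_n\to0$. Only this part of $M_n$ is considered, and all statements are local in $D$. We abbreviate $H=H_n$.

\begin{claim}\label{cl:mult}
There is an absolute constant $\delta>0$ such that, for discs $D'\Subset D''\Subset D$ and large $n$,
\[
\int_{D'}|m-2|\lesssim\mu\big(S\cap\pr^{-1}D''\big),\qquad S=\{|N_h|\ge\delta\}.
\]
\end{claim}

\begin{proof}
If $\delta$ is small and $\mu(S\cap B(p,r))\le\delta r^2$, then by Claim \ref{cl:compact} the surface is close in $B(p,r/2)$ to at most two horizontal planes, counted with multiplicity. Call $p\in M_n$ {\em tame} if this inequality holds for all $r$ below a fixed small radius. By Vitali's lemma, the points which are not tame have area $\lesssim\mu(S)$.

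Suppose that three tame points $p_1,p_2,p_3$ lie in this order on a vertical line, with $d=|p_1-p_2|\le d'=|p_2-p_3|$. At scale $d'$ there are only two planes. So $d\ll d'$, and the area ratio in $B(p_2,d'/2)$ is close to $1$. The area ratio in $B(p_2,10d)$ is close to $2$, which contradicts monotonicity. Therefore $\int(m-2)_+\lesssim\mu(S)$.

The parity of $m$ is almost everywhere constant. It is even, because $\mu(S)\to0$ by \eqref{eq:cacc} and the limit has multiplicity two. It remains to measure $\{m=0\}$. Let $b$ be at distance $r>0$ from $\pr(M_n)$, attained at $\pr(p)$. The surface misses a vertical cylinder of radius $r$ adjacent to $p$, so $\mu(S\cap B(p,8r))>\delta r^2$. Another application of Vitali's lemma completes the proof.
\end{proof}

Since $\int z\Delta_M\phi\,d\mu=0$, formulas \eqref{eq:lap} and \eqref{eq:cacc} show that $\pr_*(z\mu)/H$ converges to a harmonic function, which we call $2h$.

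\begin{claim}\label{cl:thin}
Assume that $h=0$. There is a subharmonic function $w\ge0$ in $W^{1,2}_{\rm loc}(D)$ with the following properties.
\begin{enumerate}[{\rm (a)}]
\item For each $\epsilon>0$ and large $n$, the sets $M_n\cap\{\pm z>\epsilon H\}$ are graphs $z=\pm u^\pm$ with $|\nabla u^\pm|\le\epsilon$. Wherever one of $u^\pm$ exceeds $2\epsilon H$, we have $m=2$ and $|u^+-u^-|\le\epsilon H$.
\item Extend $u^\pm$ by the constant $\epsilon H$ to functions $U^\pm$ on $D$. Then $U^\pm/H\to\max(w,\epsilon)$ weakly in $W^{1,2}$. Over any compact set $K$ we have $\limsup\,\sup|z|/H\le\max_Kw$.
\item $H^{-2}\pr_*(|N_h|^2\mu)\to\Delta(w^2)$.
\item $H^{-2}\pr_*((N_x-iN_y)^2\mu)\to2(w_x-iw_y)^2$, and this function is holomorphic.
\end{enumerate}
\end{claim}

\begin{proof}
Let $b_n$ converge in $D$. The surfaces $(M_n-(b_n,0))/H$ have a limit contained in a slab. By Claim \ref{cl:compact} and the half-space theorem \cite{HM}, it consists of at most two horizontal planes. We show that there are exactly two, counted with multiplicity, and that their heights are opposite.

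Let $\psi_r$ be a radial mollifier of radius $r$ centered at $b_n$. Then $\psi_r-\psi_{2r}=\Delta\phi$, where $\phi$ is supported in the disc of radius $2r$ and $|D^2\phi|\lesssim r^{-2}$. For $r\ge H$ and $j=0,1$, the identity $\int z^j\Delta_M\phi\,d\mu=0$ and \eqref{eq:lap}, \eqref{eq:cacc} give
\[
\Big|\int(z/H)^j(\psi_r-\psi_{2r})\,d\mu\Big|\lesssim H^2/r^2.
\]
Sum this over dyadic radii, from a fixed one down to $r\approx\Lambda H$. We get $\int\psi_r\,d\mu=2$ and $\int(z/H)\psi_r\,d\mu=0$, up to errors $o(1)+O(\Lambda^{-2})$. Since $\Lambda$ is arbitrary, our assertion follows. When the two planes are distinct the convergence is smooth, and this proves (a).

The functions $U^\pm$ are Lipschitz and $\dv T(\nabla U^\pm)\ge0$. By \eqref{eq:cacc}, $U^\pm/H$ is bounded in $W^{1,2}$ uniformly in $\epsilon$. A diagonal argument and (a) yield a common subharmonic function $w$ as in (b). The bound on $|z|$ follows from the mean value inequality on $M_n$ for the subharmonic functions $(|z|/H-c)_+$. Statement (c) follows from $\Delta_Mz^2=2|N_h|^2$ and $\pr_*(z^2\mu)/H^2\to2w^2$.

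For (d), test $\Delta_Mz=0$ with a cutoff function times the truncation of $z$ at the levels $\pm\epsilon H$. This gives
\begin{equation}\label{eq:slab}
\int_{\{|z|\le\epsilon H\}}|N_h|^2\,d\mu\lesssim\epsilon H^2.
\end{equation}
Together with (a), it shows that $\mu\{|N_h|\ge\delta\}=o(H^2)$ for every $\delta>0$. Claim \ref{cl:mult} then gives, in total variation,
\[
\pr_*\mu=m\,dx\,dy+\pr_*\big((1-|N_z|)\mu\big)=2\,dx\,dy+\tfrac12\pr_*(|N_h|^2\mu)+o(H^2).
\]
Stationarity under horizontal vector fields says that $\pr_*((I-N_h\otimes N_h)\mu)$ is divergence free. Hence the measures $q_n$ on the left of (d) satisfy $\bar\partial q_n=\partial e_n$, where the $e_n$ are measures whose mass tends to $0$. So $q_n$ is locally the sum of a holomorphic function and the Beurling transform of $e_n$. It follows that $q_n$ converges weakly to a holomorphic function $q$. By the weak $(1,1)$ inequality, the densities of $q_n$ also converge to $q$ in measure.

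It remains to identify $q$. The measures $\dv T(\nabla U^\pm)/H$ have locally bounded mass. Test them with a cutoff function times the truncation of $U^\pm/H-g$ at $\pm\lambda$, where $g$ is smooth and $W^{1,2}$-close to $\max(w,\epsilon)$. For small $\lambda$, this shows that $\nabla U^\pm/H-\nabla g$ is small in $L^2$ on the set $\{|U^\pm/H-g|<\lambda\}$. Hence $\nabla U^\pm/H\to\nabla\max(w,\epsilon)$ in measure (cf.\ \cite{BM}). In view of \eqref{eq:slab}, letting $\epsilon\to0$ gives $q=2(w_x-iw_y)^2$.
\end{proof}

The function $w$ does not detect very small necks joining the two sheets. The next claim excludes them wherever the sheets are not parallel, because the horizontal force on them cannot vanish.

\begin{claim}\label{cl:noneck}
In Claim \ref{cl:thin}, assume that $w$ is positive, affine and nonconstant on an open set. Over its compact subsets, $M_n$ consists for large $n$ of the two graphs $z=\pm u^\pm$, and $u^\pm/H\to w$ smoothly.
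\end{claim}

\begin{proof}
We may assume that the open set contains $\overline D_1$, and that $w_y>0$ and $w>10\epsilon$ there. Put $r_k=(1+2^{-k})/2$ and $r_k'=(r_k+r_{k+1})/2$, and let
\[
\nu^\pm=\dv T(\nabla U^\pm)\ge0,\qquad F_k=(\nu^++\nu^-)(D_{r_k})/H.
\]
Since $w$ is harmonic, $F_0\to0$. Fix a large constant $\Lambda$. For large $n$, we prove by induction that $F_k\le\Lambda^{-k}F_0$ for all $k$. Assume that this holds up to $k$.

Modify $W$ outside the unit disc so that $T=\nabla W$ becomes uniformly elliptic. Let $U$ be either of $U^\pm$, with measure $\nu$. Let $v_k$ solve $\dv T(\nabla v_k)=0$ in $D_{r_k}$ with boundary values $U$, and set $f=v_k-U$. Then $0\le f\lesssim H$, and testing with $\min(f,\lambda H)$ gives
\begin{equation}\label{eq:trunc}
\int_{\{f<\lambda H\}}|\nabla f|^2\lesssim\lambda F_kH^2\qquad\text{for all }\lambda>0.
\end{equation}
In particular $\int|\nabla f|^2\lesssim F_kH^2$. The Sobolev inequality in $L^4$ gives $|\{f\ge\lambda H\}|\lesssim F_k^2/\lambda^2$, so $\int f\lesssim F_kH$. Interior estimates now yield
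\[
\|v_j-v_{j-1}\|_{C^2(D_{r_j'})}\lesssim C^jF_{j-1}H\qquad(1\le j\le k).
\]
If $\Lambda>2C$, it follows that $v_k/H$ is $o(1)$-close to $w$ in $C^2(D_{r'_k})$, uniformly in $k$.

Take $\lambda$ in \eqref{eq:trunc} to be a large constant times $2^kF_k$. By Fubini's theorem there is $r\in(r_{k+1},r'_k)$ such that, for both choices of sign, the squared $W^{1,2}$ norm of $\min(f,\lambda H)$ on $\partial D_r$, with the full gradient, is $\lesssim2^k\lambda F_kH^2$. Then $f<\lambda H$ on this circle, and
\[
\oint_{\partial D_r}|\nabla f|^2\lesssim4^kF_k^2H^2.
\]
By Claim \ref{cl:thin}(a), $M_n$ consists of exactly two graphs near this circle. Its total flux across the circle vanishes, so
\begin{equation}\label{eq:force}
\oint_{\partial D_r}\big(J(\nabla U^+)+J(\nabla U^-)\big)\cdot{\bf n}=0.
\end{equation}

Write $v=v_k$, and let $T^1$ be the first component of $T$. Taylor's formula gives
\[
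J(\nabla U)-J(\nabla v)=V+O(|\nabla f|^2),\qquad V=T^1(\nabla v)\,(f_y,-f_x)-v_y\big(T(\nabla U)-T(\nabla v)\big).
\]
Both $J(\nabla v)$ and $T(\nabla v)$ are divergence free. The first term of $V$ therefore has divergence $-\nabla f\cdot DT(\nabla v)\nabla v_y$, and so
\[
\dv V=-v_y\,\nu+O(|D^2v|\,|\nabla f|^2).
\]
Since $v_y\gtrsim H$ and $|D^2v|\lesssim H$, equation \eqref{eq:force} gives $F_{k+1}\lesssim(4^kF_k+H)F_k$. If $\Lambda\ge4$ and $n$ is large, this closes the induction.

Thus $\nu^\pm=0$ in $D_{1/2}$. The functions $U^\pm$ solve the minimal surface equation there, $U^\pm/H\to w$ smoothly, and Claim \ref{cl:thin}(a) completes the proof.
\end{proof}

\subsection{A dichotomy}
Let $0<a\le1$. We say that $M$ is {\em $\eta$-close} to $C_a$ in $B(p,r)$ if each of the sets $M$ and $p+C_a$ lies, inside this ball, within distance $\eta ar$ of the other. Note that the error is measured relative to the angle. We use the same term for rotated copies of $C_a$.

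Let $M$ be as in Theorem \ref{th:asym}, with $0\in M$, and set
\[
H(R)=\min_{P\text{ plane}}\ \sup_{M\cap B_R}\dist(\cdot,P)\in(0,R].
\]

\begin{claim}\label{cl:dich}
As $R\to\infty$, one of the following holds.
\begin{enumerate}[{\rm (A)}]
\item $H(2R)/H(R)\to1$.
\item $H(2R)/H(R)\to2$, and $M$ is $o(1)$-close in $B_R$ to a rotated copy of $C_{a_R}$, where $a_R$ is comparable to $H(R)/R$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $R_n\to\infty$, and assume at first that
\begin{equation}\label{eq:growth}
H(tR_n)\lesssim t^{5/4}H(R_n)\qquad\text{for all }t\ge1.
\end{equation}
We show that for some $A\in[0,1]$,
\begin{equation}\label{eq:affine}
H(tR_n)/H(R_n)\to At+1-A\qquad\text{for all }t>0.
\end{equation}
If $M/R_n$ converges to two distinct planes, this holds with $A=1$.

Otherwise, apply the previous subsection to $M/R_n$, with $H_n=H(R_n)/R_n$ and the best plane as $\{z=0\}$. Comparing best planes at consecutive dyadic scales, \eqref{eq:growth} gives $|z|\lesssim t^{5/4}H_n$ over $D_t$ for each $t\ge1$ and large $n$. So $h$ is affine, and a rigid motion of size $O(H_n)$ makes $h=0$. Since $\int_{D_t}|\nabla w|^2\lesssim t^{5/2}$, the entire function $(w_x-iw_y)^2$ is constant. After a rotation $w$ depends only on $y$. As it is convex and nonnegative,
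\[
w=A|y-y_0|+c\qquad\text{with }A,c\ge0.
\]
By Claim \ref{cl:thin}(b), the limit in \eqref{eq:affine} is $\sup_{D_t}w$. This proves \eqref{eq:affine}. If $A=1$ then $w=|y|$, and $M/R_n$ is $o(1)$-close to $C_{H_n}$ in $B_1$. This follows from Claim \ref{cl:noneck} away from the axis, and from Claim \ref{cl:thin} and the first step of its proof near the axis.

Next we show that \eqref{eq:growth} always holds. Choose $R_n'\ge R_n$ maximizing $H(R)R^{-5/4}$ on $[R_n,\infty)$ up to a factor $1.01$. Then \eqref{eq:affine} applies to $R'_n$ and gives $H(R_n'/2)\ge(\frac12-o(1))H(R_n')$. By the choice of $R_n'$, this forces $R_n'\le2R_n$. Hence $H(R_n)\ge H(R_n')/3$, and \eqref{eq:growth} follows.

Finally, put $\gamma(R)=H(2R)/H(R)-1$. By \eqref{eq:affine},
\[
0\le\gamma(R)\le1+o(1),\qquad\gamma(2R)=\frac{2\gamma(R)}{1+\gamma(R)}+o(1).
\]
So $\gamma(2^k)$ tends to $0$ or to $1$, and by \eqref{eq:affine} so does $\gamma(R)$.
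\end{proof}

\subsection{Surfaces near two crossing planes}
In this subsection all constants are independent of $a\in(0,1]$. Let $\eta$ be small and let $M\in\Mcal$ be $\eta$-close to $C_a$ in $B_1$. Away from the axis, $M$ splits into four pieces, one near each half-plane. Each has multiplicity one because $\Theta\le2$. By Allard's theorem, over $D_{1/2}\cap\{|y|\ge1/64\}$ the surface consists of graphs whose $C^2$ distance to $\pm ay$ is $\lesssim\eta a$. We call them the {\em wings}.

\begin{claim}\label{cl:persist}
For every small $\eta>0$ there is $\delta>0$ with the following property. Let $M\in\Mcal$ be $\eta$-close to $C_a$ in $B_1$. Assume that $\int_{B_1}N_x^2\,d\mu\le\delta^2a^2$, and that the gradients of the wings over $(0,\pm\frac14)$ are within $\delta a$ of $\pm ae_y$. Then $M$ is $(\eta/100)$-close to $C_a$ in $B(p,\frac34)$, for some point $p=(0,O(\eta),O(\eta a))$.
\end{claim}

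\begin{proof}
Take counterexamples with $\delta\to0$. If $a$ is bounded below, their limit has $N_x=0$ in $B_1$. By Claim \ref{cl:compact} it is a pair of planes, and the hypothesis on the gradients makes it a translate of the limit cone. This is a contradiction.

If $a\to0$, use Claim \ref{cl:thin} with $H=a$. After division by $a$, the wings converge to functions of the form $\pm y+{\rm const}$. So the harmonic function $h$ is constant, and a vertical translation makes it zero. Since $\int N_x^2\,d\mu=o(a^2)$, the limits in (c) and (d) are opposite. Thus $\Delta(w^2)$ is holomorphic, and it equals $2$ on the wings. Hence $w^2$ is real analytic, and $w=|y-y_0|$ on the whole disc. As in the proof of Claim \ref{cl:dich}, the surfaces are then $o(1)$-close to a translate of $C_a$, again a contradiction.
\end{proof}

\begin{claim}\label{cl:graphs}
Let $M=M_n\in\Mcal$ be $o(1)$-close to $C_a$ in $B_2$, where $a=a_n$, and set $E^2=\int_{B_1}N_x^2\,d\mu$. Then $E/a\to0$. For large $n$ there are Lipschitz functions $u_1,u_2$ on $D=D_{1/4}$, numbers $c_1=a+o(a)$ and $c_2=-a+o(a)$, and a closed set $Z\subset\{|y|\le o(1)\}$ with the following properties.
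\begin{enumerate}[{\rm (a)}]
\item $|\nabla u_1-ae_y|\le a/10$ and $|\nabla u_2+ae_y|\le a/10$. Over $D\setminus Z$, the surface $M\cap B_1$ is the union of the graphs of $u_1$ and $u_2$.
\item Over each point of $Z$, the heights of both graphs and of all points of $M\cap B_1$ differ by $\lesssim E$. The part $M_Z$ of $M\cap B_1$ over $Z$ satisfies
\[
a^2\big(|Z|+\mu(M_Z)\big)+\int_{M_Z}|N_h|^2\,d\mu+\int_Z|m-2|\lesssim E^2.
\]
\item The functions $f_i=u_i-c_iy$ satisfy $\int_D|\nabla f_i|^2\lesssim E^2$ and $L_if_i=\dv F_i$. Here $L_i=\dv(DT(c_ie_y)\nabla\,\cdot\,)$, and $F_i$ is a vector measure of mass $\lesssim E^2/a$.
\end{enumerate}
\end{claim}

\begin{proof}
For fixed $s>0$, \eqref{eq:cacc} on discs of radius $s$ gives $\int_{\{|y|<s\}}|N_h|^2\,d\mu\lesssim a^2s$. On $\{|y|\ge s\}$ we have $N_x=o(a)$. Hence $E/a\to0$.

{\em A stopping time.} Fix a small $\eta$, and take $\delta$ from Claim \ref{cl:persist}. We build a tree of dyadic intervals $I\subset[-\frac14,\frac14]$. Each comes with a point $p_I=(x_I,y_I,z_I)$, where $x_I$ is the midpoint of $I$, such that $M$ is $\eta$-close to $C_a$ in $B_I=B(p_I,16|I|)$. We start with the intervals of length $1/64$ and $y_I=z_I=0$. If the rescaled hypotheses of Claim \ref{cl:persist} hold in $B_I$, we add both halves of $I$, with points on the new axis provided by that claim. Otherwise we say that $I$ is {\em stopped}. The tree is finite because $M$ is smooth and embedded.

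By induction, the part of $M\cap B_1$ over the disc of radius $8|I|$ about $(x_I,y_I)$ lies in $B_I$. Also, the balls of adjacent intervals of equal length overlap, so their cones are $O(\eta)$-close to each other. Passing to ancestors, we obtain
\begin{equation}\label{eq:axes}
a|y_I-y_{I'}|+|z_I-z_{I'}|\lesssim\eta a\big(|I|+|I'|+|x_I-x_{I'}|\big).
\end{equation}
Consider the sets
\begin{align*}
Q_I^\pm&=\{|x-x_I|\le2|I|,\ |I|\le\pm(y-y_I)\le6|I|\},\\
Q_I^*&=\{|x-x_I|\le3|I|,\ |I|/2\le|y-y_I|\le7|I|\}.
\end{align*}
Over $Q_I^*$ the surface consists of two graphs whose separation is comparable to $a|I|$. Hence the sets $Q_I^*$ have bounded overlap.

Let $\Omega^\pm$ be the union of $D\cap\{\pm y\ge1/16\}$ and all the $Q_I^\pm$. The rest of $D$ is covered by
\[
Z=\bigcup_{I\text{ stopped}}\overline I\times\big[y_I-|I|,\,y_I+|I|\big].
\]
On $\Omega^+\cup\Omega^-$, let $u_1$ be the sheet with gradient near $ae_y$, and $u_2$ the other one. Then $u_1-ay$ and $u_2+ay$ are $O(\eta a)$-Lipschitz there. For a point of $Q_I^\pm$ and a point within distance $|I|/2$ of it, this is the gradient bound on the wings. For the remaining pairs it follows from \eqref{eq:axes}. Extending these functions to $D$ gives (a).

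{\em Estimates on the wings.} Let $u$ be one of the four wings, continued over $\Omega^+$ or $\Omega^-$. The derivative $u_x$ solves a linear elliptic equation, and the minimal surface equation expresses $u_{yy}$ in terms of $\nabla u_x$. So the oscillation $o_I$ of $\nabla u$ on $Q_I^\pm$ satisfies
\[
|I|^2o_I^2\lesssim\int_{Q_I^*}u_x^2,\qquad\text{and hence}\qquad\sum_I|I|^2o_I^2\lesssim E^2.
\]
For the same reason, $\nabla u=ce_y+O(E)$ on the part of the wing at a fixed distance from the axis, where $c=\pm a+o(a)$ is a constant. The rectangle of an interval meets that of its parent. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:chain}
\sum_I|I|^2\sup_{Q_I^\pm}|\nabla u-ce_y|^2\lesssim E^2+\sum_I|I|^2\sum_{I'\supseteq I}\Big(\frac{|I'|}{|I|}\Big)^{1/2}o_{I'}^2\lesssim E^2.
\end{equation}

If $I$ is stopped, then either the supremum in \eqref{eq:chain} is at least $\delta a/2$ for some wing, or $\int_{B_I}N_x^2\,d\mu\ge\delta^2a^2|I|^2$. We use \eqref{eq:chain} for intervals of the first kind. For those of the second kind we use Vitali's lemma and the disjointness of the stopped intervals. This gives
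\[
\sum_{I\text{ stopped}}a^2|I|^2\lesssim E^2.
\]
Over the rectangle of a stopped interval, the heights differ by $\lesssim a|I|$ and each term in (b) is $\lesssim a^2|I|^2$. This follows from the area bound, from \eqref{eq:cacc}, and, when $a$ is small, from Claim \ref{cl:mult}. Thus (b) holds. Since $E=o(a)$, it also follows that $Z\subset\{|y|\le o(1)\}$.

{\em The equations.} Let $c_i$ be the constant in \eqref{eq:chain} for $u_i$ on $\Omega^+$, and put $\tau^2=E^2+\sum_i\int_D|\nabla f_i|^2=o(a^2)$. By (b), stationarity under the fields $\phi(x,y)e_z$ and $\phi(x,y)e_y$ says that $\sum_iT(\nabla u_i)$ and $\sum_iJ(\nabla u_i)$ are divergence free up to errors of mass $O(E^2/a)$ and $O(E^2)$, respectively. Since $DJ(ce_y)=-c\,DT(ce_y)$, Taylor's formula gives
\[
L_1f_1+L_2f_2=\dv O(\tau^2/a),\qquad c_1L_1f_1+c_2L_2f_2=\dv O(\tau^2),
\]
with the errors measured in mass. Hence $L_if_i=\dv O(\tau^2/a)$.

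Suppose that $\tau/E\to\infty$. Modulo constants, the functions $f_i/\tau$ converge to solutions of elliptic equations with constant coefficients. By \eqref{eq:chain}, the gradients of the limits vanish on $\{y>0\}$, while one of them is a nonzero constant on $\{y<0\}$. This is impossible. So $\tau\lesssim E$, which proves (c).
\end{proof}

We now come to the decay estimate. Define
\[
\Ecal(r)=\min_{|e|=1}\ \frac1{r^2}\int_{M\cap B_r}(N\cdot e)^2\,d\mu\le2\pi.
\]

\begin{claim}\label{cl:decay}
There is an absolute constant $C_0$ with the following property. If $\rho\in(0,\frac18)$ and $M_n$ is as in Claim \ref{cl:graphs}, then for large $n$
\[
\Ecal(\rho)\le C_0\rho^2\,\Ecal(1)+\rho\,\Ecal(\rho^2).
\]
\end{claim}

\begin{proof}
Since $\Ecal(1)=o(a^2)$, its minimizing direction is $\pm e_x+(o(1),o(1),o(a))$. Rotating the cone accordingly preserves $o(1)$-closeness, so we may assume that $E^2=\Ecal(1)$. After a translation of size $o(1)$, which will not affect the limits below, both $f_i$ have mean zero. Then $f_i/E\to g_i$ weakly in $W^{1,2}$, and smoothly off the axis. By Claim \ref{cl:graphs}(c), $g_i$ is harmonic when viewed on the limit $P_i$ of the planes $z=c_iy$.

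The measures $E^{-2}N_x^2\mu$ converge. Off the axis, the limit is given by a constant multiple of $(\partial_xg_i)^2$ on each $P_i$. Let $\kappa$ be the part of the limit on the axis. We show that $\kappa$ is a constant multiple $\kappa_0\,dx$ of length.

Take $\xi,\chi\in C_c^\infty(-\frac18,\frac18)$ with $\chi=1$ near $0$, and consider the field
\[
Y=\chi(y)\big(-\xi(x),\ \xi'(x)y,\ \xi'(x)z\big).
\]
On any surface, in a strip $|y|<s$ where $\chi=1$,
\begin{equation}\label{eq:divY}
\dv_MY=2\xi'N_x^2-\xi''N_x(yN_y+zN_z).
\end{equation}
We compare $M$ with the two minimal graphs over $D_{1/5}$ with boundary values $c_iy+Eg_i$. The integral of the tangential divergence of $Y$ vanishes on $M$ and on each comparison graph.

For a graph $z=c_iy+f$, expand the integrand in powers of $(f,\nabla f)$. Since $Y$ is tangent to the plane $z=c_iy$, the linear term has integral zero for every $f$. By \eqref{eq:divY} this term vanishes pointwise for $|y|<s$, so its integral over $|y|\ge s$ is zero too. By smooth convergence, the contributions of $|y|\ge s$ for $M$ and for the comparison graphs agree up to $o(E^2)$. Hence so do the contributions of $|y|<s$, and
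\begin{equation}\label{eq:inner}
\int_{M\cap\{|y|<s\}}\dv_MY\,d\mu=\big(O(s)+o(1)\big)E^2.
\end{equation}

Off $Z$ we have $|yN_y+zN_z|\le|f_i|+|y|\,|\nabla f_i|$. Morrey's inequality gives $|f_i|\lesssim\|\nabla f_i\|_{L^4}\lesssim\sqrt{aE}$. So on $M_Z$ we have $|z|\lesssim\sqrt{aE}$ and $y=o(1)$, and Claim \ref{cl:graphs}(b) gives $\int_{M_Z}(yN_y+zN_z)^2d\mu=o(E^2)$. Therefore
\[
\lim_{s\to0}\ \limsup_{n\to\infty}\ E^{-2}\int_{\{|y|<s\}}(yN_y+zN_z)^2\,d\mu=0.
\]
With \eqref{eq:divY} and \eqref{eq:inner}, this gives $\int\xi'\,d\kappa=0$, as required.

Next consider directions $e=e_x+\beta e_y+\gamma e_z$ with $|a\beta|+|\gamma|\lesssim E$. Smooth convergence on the wings shows that, up to a factor tending to $\pm1$, the minimizing direction of $\Ecal(r)$ has this form for each fixed $r<1/8$. By Claim \ref{cl:graphs}, the function $(N\cdot e-N_x)/E$ is, up to an error tending to $0$ in $L^2$, a constant on each wing and zero on $M_Z$. Replacing $e_x$ by $e$ therefore leaves $\kappa$ unchanged. It subtracts from $\partial_xg_i$ the constant $\lim(\gamma-\beta c_i)/E$, and these two constants can be chosen freely. Consequently
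\[
\Ecal(r)/E^2\to V(r)+2\kappa_0/r,
\]
where $V(r)$ is a bounded multiple of the sum of the variances of the harmonic functions $\partial_xg_i$ on $P_i\cap B_r$. Since $0\le V(r)\lesssim r^2$, the claim follows.
\end{proof}

\subsection{Completion of the proof}
We show that alternatives (A) and (B) of Claim \ref{cl:dich} give statements {\em (i)} and {\em (ii)}, respectively. Below, $\epsilon>0$ is arbitrarily small and may change from line to line. Constants may depend on $M$ and $\epsilon$.

\begin{proof}[Proof that {\rm (A)} implies (i)]
We have $H(tR)\lesssim t^\epsilon H(R)$ for $t,R\ge1$. Comparing best planes at dyadic scales shows that their directions converge, say to the horizontal one. It also shows that $M\cap B_{tR}$ lies within $O(t^\epsilon H(R))$ of a horizontal plane depending only on $R$. In particular $|z|\lesssim R^\epsilon$ on $M\cap B_R$.

Thus the limits in the proof of Claim \ref{cl:dich} can be taken using only vertical translations, and they have $w=1$. So $U^\pm/H\to1$ in $L^2$, with bounded $W^{1,2}$ norm. This implies uniform convergence on most circles. By Claim \ref{cl:thin}(a), for all $r\in[R,2R]$ outside a set of length $o(R)$, the surface consists of two graphs of small slope near $\partial D_r$. Let $\bar z$ be their mean height.

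By \eqref{eq:lap},
\[
\Delta\,\pr_*(z\mu)=\dv\dv\,\pr_*(zN_h\otimes N_h\,\mu).
\]
By \eqref{eq:cacc}, the measure on the right has mass $\lesssim R^\epsilon$ in $D_R$. Liouville's theorem shows that $\pr_*(z\mu)$ is a constant plus a Calder\'on--Zygmund integral of this measure. Call the constant $2c$. By the weak $(1,1)$ inequality, for each $\lambda>0$ the density of $\pr_*(z\mu)$ is within $\lambda$ of $2c$ on $D_{2R}$, outside a set of area $O(R^\epsilon)$. On the circles above, this density is $2\bar z+O(R^\epsilon\sum|N_h|^2)$, where the sum is over the two sheets.

By Fubini's theorem we can choose one of these circles on which $\oint|\nabla\bar z|^2$ and the length of $\{|\bar z-c|>\lambda\}$ are both $O(R^{\epsilon-1})$. Then $|\bar z-c|\le\lambda+o(1)$ on the whole circle. A vertical translation makes $c=0$.
\end{proof}

\begin{proof}[Proof that {\rm (B)} implies (ii)]
Fix a small $\rho$ and put $s_k=\Ecal(\rho^{-k})$. By Claim \ref{cl:decay},
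\[
s_k\le C_0\rho^2s_{k+1}+\rho s_{k-1}\qquad\text{for all large }k.
\]
The sequence $(2\rho)^k$ satisfies the reverse inequality, $s_k$ is bounded, and $C_0\rho^2+\rho<1$. The maximum principle gives $s_k\lesssim(2\rho)^k$. Since $\rho$ is arbitrary,
\[
\Ecal(R)\lesssim R^{-1+\epsilon}.
\]

Apply Claim \ref{cl:graphs} at scale $R$, with the minimizing direction as axis. It provides two planes whose normals differ from those of the wings by $O(R^{-1/2+\epsilon})$. Comparing the scales $R$ and $2R$, we see that these normals converge at the same rate. The angle between them is comparable to $H(R)/R=R^{-o(1)}$, so the limit planes are distinct. Thus $M$ has a unique tangent cone at infinity, which we take to be $C_a$ with $0<a\le1$. Moreover $\int_{B_R}N_x^2\,d\mu\lesssim R^{1+\epsilon}$.

Now apply Claim \ref{cl:graphs} with this fixed cone at all large dyadic scales, and patch the resulting functions by a partition of unity on dyadic annuli. We obtain entire graphs $z=ay+f_1$ and $z=-ay+f_2$ with $|\nabla f_i|\le a/5$. Their union agrees with $M$ except over a set $Z$, and over $D_R$ we have
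\begin{equation}\label{eq:global}
|Z|+\mu(M_Z)+\int|\nabla f_i|^2\lesssim R^{1+\epsilon},\qquad\sup|f_i|+\sup_Z|y|+\sup_{M_Z}|z|\lesssim R^{1/2+\epsilon}.
\end{equation}
The bound on $f_i$ is Morrey's inequality with exponent slightly above $2$. The last two bounds then follow from Claim \ref{cl:graphs}(b). These graphs are also Lipschitz graphs over the $(x,z)$-plane, with the same estimates, and only these estimates are used below. So it suffices to prove that $\nabla f_i\to0$ and that $f_1+f_2$ tends to a constant in the regions $|y|\ge\delta|x|$. A translation then makes both constants zero.

Put $L=\dv(DT(ae_y)\nabla\,\cdot\,)$. As in Claim \ref{cl:graphs}, $Lf_i=\dv F_i$ with $|F_i|(D_R)\lesssim R^{1+\epsilon}$. Let $K$ be the gradient of the fundamental solution of $L$. By Liouville's theorem,
\[
f_i(b)={\rm const}+\int\big(K(b-b')-{\bf 1}_{\{|b'|>1\}}K(-b')\big)\cdot dF_i(b').
\]
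Hence
\begin{equation}\label{eq:L1}
\int_{D_R}|f_i|\lesssim R^{2+\epsilon},\qquad\int_{D_R}f_i^2\lesssim R^{5/2+\epsilon}.
\end{equation}

The sum $f=f_1+f_2$ satisfies a better estimate. Let $\phi\in C_c^\infty(D_R)$ satisfy $|D^j\phi|\lesssim R^{-j}$ for $j\le6$. We claim that
\begin{equation}\label{eq:better}
\Big|\int fL\phi\Big|\lesssim R^{-1/20}.
\end{equation}
Let $\psi$ be the product of $\phi(x,0)+y\phi_y(x,0)/(1+a^2)$ and a cutoff function of $y/R$. Then $\chi=\phi-\psi-a^2y\psi_y$ vanishes to second order on $y=0$. Consider the field
\[
Y=(\psi+\chi)e_z-z\nabla\psi.
\]
On the planes $z=\pm ay$ we have $Y\cdot(0,\mp a,1)=\phi$. The tangential divergence of $Y$ depends only on the symmetric part $S$ of $DY$. This part vanishes on the axis, and $|D^jS|\lesssim R^{-1-j}$ for $j=1,2$.

By \eqref{eq:global}, replacing $M$ by the two graphs in $\int\dv_MY\,d\mu=0$ costs $O(R^{-1/2+\epsilon})$. Expand the integral over the $i$-th graph in $(f_i,\nabla f_i)$. The constant term is zero, the linear term is $-\int f_iL\phi$, and the remainder is bounded by a constant times
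\[
R^{-2}\int_{D_{CR}}\big(|y|\,|\nabla f_i|^2+|f_i|\,|\nabla f_i|+R^{-1}f_i^2\big).
\]
By \eqref{eq:global} and \eqref{eq:L1}, the last two terms contribute $O(R^{-1/4+\epsilon})$. The first contributes $O(R^{-1/10+\epsilon})$ on $|y|\le R^{9/10}$. On $|y|\ge R^{9/10}$ the graphs are minimal, and Caccioppoli's inequality with \eqref{eq:L1} gives $\int|\nabla f_i|^2\lesssim R^{7/10+\epsilon}$. This proves \eqref{eq:better}.

Let $f^r$ be the convolution of $f$ with a mollifier of scale $r$ which is radial in coordinates where $L$ is the Laplacian. By \eqref{eq:better}, for each fixed $\Lambda$,
\[
|f^r-f^{2r}|+r|\nabla f^r-\nabla f^{2r}|\lesssim r^{-1/20}\qquad\text{on }D_{\Lambda r}.
\]
Sum over dyadic scales, using that $f$ is sublinear. We find a constant $c$ such that $f^r-c\to0$ uniformly on $D_{\Lambda r}$.

Finally, take a point with $|y|\ge\delta|x|$ at distance $R$ from the origin. Near it, \eqref{eq:L1} and interior estimates give $|D^jf_i|\lesssim R^{\epsilon-j}$. So $\nabla f_i\to0$ and $|Lf|\lesssim R^{\epsilon-3}$. If $r$ is a small multiple of $R$, then $|f-f^r|\lesssim R^{\epsilon-1}$ at this point. Hence $f\to c$.
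\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

\noindent
Let $M$ be as in the theorem and nonflat. By Claim \ref{cl:compact} it lies in $\Mcal$, and we place it as in Theorem \ref{th:asym}.

Given a vector $v\ne0$, a {\em $v$-chord} is a segment parallel to $v$ with both endpoints on $M$, or a single point at which $v$ is tangent to $M$. Its {\em level} is $v\cdot p$, where $p$ is its midpoint. Limits of chords are chords. We use Alexandrov reflection in the following form; cf.\ \cite{Schoen,KKS}.

\begin{claim}\label{cl:chord}
Assume that the level $\ell$ of some $v$-chord is maximal among the $v$-chords on all nearby lines. Then $M$ is symmetric about the plane $\{v\cdot p=\ell\}$.
\end{claim}

\begin{proof}
Take $v=e_z$ and $\ell=0$. Along these lines, $M\cap\{z>0\}$ is a graph $z=u$ without vertical tangent planes, and every other point of $M$ under it satisfies $z\le-u$. If the chord is a segment, the reflected graph touches $M$ from one side at the lower endpoint, and the maximum principle applies.

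If the chord is a point, write $M$ near it as the graph of a function $g(s,z)$ over its tangent plane. For $z>0$ we have $g_z\ne0$, say $g_z>0$. Suppose that $g(s,-z)>g(s,z)$ for some small $s$ and $z>0$. Then $g(s,-z)=g(s,z')$ for some $z'>z$, which gives a chord of positive level. So $g(s,z)-g(s,-z)\ge0$ for $z\ge0$, and Hopf's boundary point lemma shows that this function vanishes.

In both cases, analytic continuation completes the proof.
\end{proof}

\begin{claim}\label{cl:sym}
The surface $M$ is symmetric about $\{z=0\}$, and $M\cap\{z>0\}$ is a graph with $N_z\ne0$. In case {\em (ii)} of Theorem \ref{th:asym}, the same holds with $y$ in place of $z$.
\end{claim}

\begin{proof}
It suffices to show that no vertical chord has positive level. Indeed, the same argument then excludes negative levels, and Claim \ref{cl:chord} applies. Note that by Theorem \ref{th:asym}, $M$ is not symmetric about any plane $\{z=\ell\}$ with $\ell\ne0$. In case {\em (i)} we conclude by maximizing the level over $\overline D_{r_k}$ and using Claim \ref{cl:chord}.

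In case {\em (ii)}, let $\lambda(c)$ be the supremum of $0$ and the levels of the vertical chords in the plane $\{x=c\}$. It is attained when positive, because $f_1+f_2\to0$. By Claim \ref{cl:chord}, $\lambda$ is not a positive constant. Suppose that it is not constant. After a translation and a reflection in $x$, we have $\lambda(0)<\ell<\lambda(x_0)$ for some $x_0,\ell>0$.

Near a chord of level $\lambda(x_0)$ there is a vertical chord of level greater than $\ell$ which is transverse to $M$ at both ends. This is clear if the upper endpoint is transverse. Otherwise, since $M$ contains no vertical line, the projection has ordinary fold points near that endpoint, and these give such chords. A transverse chord persists under small changes of direction.

Let $v=(-\delta,0,1)$, and consider the lines parallel to $v$ through the set
\[
K=\{(x,y,0)\colon(|y|-\Lambda)_+\le x\le R\}.
\]
We choose $\Lambda$ large, then $\delta>0$ small, and then $R$ large. By the above, some interior line carries a $v$-chord of level greater than $\ell$. A chord on the line through $(x,y,0)$ with mean height $\bar z$ has level $(1+\delta^2)\bar z-\delta x$. We check that this is less than $\ell$ on $\partial K$.

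On the side $x=0$ this follows by compactness from $\lambda(0)<\ell$. On the sides $x=|y|-\Lambda$, each line misses $\Ncal$ and meets each of the two graphs once. Since $f_1+f_2\to0$ and $\nabla f_i\to0$ there, we have $|\bar z|\le(\ell+\delta|y|)/4$. So the level is at most $\ell/2+\delta\Lambda<\ell$. On the side $x=R$, either the endpoints lie on different graphs, or one of them lies in $\Ncal$ and $|y|\lesssim R^{3/4}$. In both cases $|\bar z|\lesssim R^{3/4}$, and the level is negative.

By Claim \ref{cl:chord}, $M$ is symmetric about a plane orthogonal to $v$. This is impossible, since such a reflection does not preserve the direction of the axis of $C_a$. Hence $\lambda=0$. The argument for the variable $y$ is the same.
\end{proof}

Being embedded, $M$ meets its planes of symmetry orthogonally.

\begin{proof}[Proof of Theorem \ref{th:main} in case (i)]
The upper half of $M$ is the graph of a function $u>0$ over a connected domain containing the circles $\partial D_{r_k}$. The complement of this domain is a nonempty, locally finite union of disjoint closed Jordan discs $K_j$. We show that there is only one.

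The rows of the matrix $(I+\nabla u\otimes\nabla u)/W(\nabla u)$ are, up to sign, the conjugate differentials of $y$ and $x$ on $M$. They are closed and vanish along each $\partial K_j$. So this matrix is the Hessian of a function $\Phi$, which extends to a convex $C^1$ function on $\R^2$ that is affine on each $K_j$. The map $\zeta(b)=b+\nabla\Phi(b)$ is an expanding homeomorphism of the plane. It is a translation on each $K_j$ and a conformal coordinate on the graph; see \cite[\S5]{Osserman} and \cite{Traizet}.

We work in the coordinate $\zeta\in\mathbb C$. Then $u$ is harmonic outside the discs, and $u=0$ and $|\nabla u|=1$ on their boundaries. Extended by zero, $u$ is a subharmonic function of growth $O(|\zeta|^\epsilon)$, and $\Delta u$ is the arclength measure on $\bigcup\partial K_j$. Hence the length of $\bigcup\partial K_j$ in $D_r$ is $O(r^\epsilon)$, and Hadamard's representation gives
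\[
4\pi u_\zeta=\sum_k\int_{\partial K_k}\frac{ds'}{\zeta-\zeta'}.
\]
Along $\partial K_j$ we have $(2u_\zeta)^2d\zeta=-d\bar\zeta$. Let $\tau_j$ be the length of $\partial K_j$. Computing $\frac1{2\pi i}\oint\zeta(4\pi u_\zeta)^2d\zeta$ around $K_j$ in two ways, we get
\begin{equation}\label{eq:holes}
4\pi|K_j|=\tau_j^2+2\sum_{k\ne j}\int_{\partial K_j}\int_{\partial K_k}\frac{\zeta}{\zeta-\zeta'}\,ds'\,ds.
\end{equation}
By the isoperimetric inequality, the sum on the right is nonpositive.

For large $r$, choose a radial function $\chi\ge0$ which is constant on every $K_j$, equals $1$ on $D_r$, vanishes outside $D_{2r}$, and satisfies $|\nabla\chi|\le2/r$. This is possible by the bound on the length. Multiply \eqref{eq:holes} by $\chi|_{K_j}$, sum over $j$, and symmetrize:
\[
\sum_{j\ne k}\int_{\partial K_j}\int_{\partial K_k}\re\frac{\chi(\zeta)\zeta-\chi(\zeta')\zeta'}{\zeta-\zeta'}\,ds'\,ds\le0.
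\]
The integrand equals $1$ on $D_r\times D_r$, and elsewhere its modulus is at most $Cr/\max(|\zeta|,|\zeta'|)$, where $C$ is absolute. Let $X(r)$ be the measure of the set of pairs $(\zeta,\zeta')\in D_r\times D_r$ lying on different curves. Then, for all large $r$,
\[
X(r)\lesssim\sum_{k\ge1}2^{-k}\big(X(2^kr)-X(r)\big).
\]

Suppose that there are at least two discs. Then $X(r)>0$ for large $r$, and $X(r)=O(r^\epsilon)$ for every $\epsilon>0$. Given $\delta>0$, choose $r$ almost maximizing $X(r)r^{-\delta}$ on a far half-line, so that $X(2^kr)\le(1+\delta)2^{k\delta}X(r)$ for all $k$. This gives
\[
1\lesssim\sum_{k\ge1}2^{-k}\big((1+\delta)2^{k\delta}-1\big),
\]
which is false for small $\delta$.

So there is a single disc, and by \eqref{eq:holes} it is round. Thus $M$ meets a plane orthogonally along a circle. By uniqueness in Bj\"orling's problem, $M$ is a catenoid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} in case (ii)]
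Write $a=\tan\theta$, and let $\Sigma=M\cap\{y>0,\,z>0\}$. Its closure is the quotient of $M$ by the two reflections, so $\Sigma$ is connected. Its boundary has right-angled corners at the points of $M$ on the $x$-axis.

{\em Step 1: a conformal coordinate.} On $\Sigma$ we have $N_yN_z\ne0$, and the sign is negative by the behavior at infinity. So $y$ and $z$ increase together along every level curve of $x$. Each such curve starts on $\partial\Sigma$ and diverges, and by Theorem \ref{th:asym} there is exactly one for each value of $x$. In particular $\Sigma$ is simply connected.

The harmonic function $x$ is even under both reflections, so it has no local extremum on $\overline\Sigma$. Hence every boundary point is the initial point of one of these curves, and $x\colon\partial\Sigma\to\R$ is a homeomorphism. The harmonic conjugate $t$ of $x$ is therefore constant on $\partial\Sigma$, say zero. With the right sign, $t$ increases to $+\infty$ along each level curve, and $(y/t,z/t)\to(\cos\theta,\sin\theta)$ there. Thus $\zeta=x+it$ maps $\Sigma$ conformally onto the upper half-plane.

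Since $y_t,z_t>0$, conformality lets us write
\[
y_t+iy_x=\cos\varphi,\qquad z_t+iz_x=\sin\varphi,
\]
with $\varphi$ holomorphic and $0<\re\varphi<\pi/2$. The function $G=e^{i\varphi}$ is the stereographic Gauss map with respect to the $x$-axis, and it is meromorphic on $M$. It is real where $y=0$ and imaginary where $z=0$.

{\em Step 2: uniform behavior at infinity.} By the Herglotz representation, the functions
\[
p=y-t\cos\theta,\qquad q=z-t\sin\theta
\]
are the Poisson integrals of their boundary values, and so they are nonnegative. Put $\sigma=p\cos\theta+q\sin\theta$, which is positive since $M$ is not flat. We have
\[
\sigma_t+i\sigma_x=\cos(\varphi-\theta)-1=-\tfrac12\big((p_t+ip_x)^2+(q_t+iq_x)^2\big).
\]
Harnack's inequality gives $|\nabla p|\le p/t$ and $|\nabla q|\le q/t$. Therefore
\begin{equation}\label{eq:sigma}
|\nabla\sigma|\le\tfrac12\big(|\nabla p|^2+|\nabla q|^2\big)\lesssim\sigma^2/t^2.
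\end{equation}
So $1/\sigma$ converges to a constant as $t\to\infty$, with an error $O(1/t)$ that is uniform in $x$. This constant is not zero, because $\sigma(0,t)=o(t)$. Hence $\sigma\to\sigma_\infty\in(0,\infty)$ uniformly. Since $y$ and $z$ increase with $t$, the functions $p$ and $q$ are bounded on all of $\Sigma$. In particular, $\varphi\to\theta$ uniformly as $t\to\infty$.

{\em Step 3: comparison with the Scherk surface.} On the Scherk surface \eqref{eq:omega}, the functions corresponding to $p$ and $q$ are
\[
p_0=\frac1{\sin\theta}\log\Big|\frac{G+e^{i\theta}}{G+e^{-i\theta}}\Big|,\qquad
q_0=\frac1{\cos\theta}\log\Big|\frac{G+e^{i\theta}}{G-e^{-i\theta}}\Big|.
\]
We view them on $\overline\Sigma$ through the Gauss map of $M$. They are bounded, nonnegative and harmonic. Moreover, $p_0$ vanishes where $y=0$ and $q_0$ vanishes where $z=0$.

Let $\varrho\ge0$ be the infimum over $\partial\Sigma$ of the function that equals $p_0/y$ where $y>0$ and $q_0/z$ where $z>0$. By the maximum principle, the functions
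\[
\hat p=p_0-\varrho p,\qquad\hat q=q_0-\varrho q,\qquad\hat\sigma=\hat p\cos\theta+\hat q\sin\theta
\]
are nonnegative on $\Sigma$. Let $f=\omega_0/d\zeta-\varrho$, where $\omega_0$ is pulled back by $G$. This function is meromorphic on $M$. It is holomorphic near $\partial\Sigma$ and real on $\partial\Sigma$. Differentiation gives
\begin{equation}\label{eq:dp}
d\hat p=\im\big(f\,(\cos\varphi-\cos\theta)\,d\zeta\big),\qquad d\hat q=\im\big(f\,(\sin\varphi-\sin\theta)\,d\zeta\big).
\end{equation}
By Step 2, $\hat\sigma$ has a uniform limit $\hat\sigma_\infty\ge0$ as $t\to\infty$.

{\em Step 4: $\hat\sigma_\infty=0$.} Suppose not. The maximum principle in a strip gives $c>0$ such that
\begin{equation}\label{eq:hopf}
\hat\sigma\ge ct\qquad\text{for }0\le t\le1.
\end{equation}
Take boundary points at which the ratio defining $\varrho$ tends to its infimum. Since $y$ and $z$ play symmetric roles, we may assume that they lie in $\{z=0\}$. Translate them to $x=0$. The translated points converge to a point $o$, and the translated surfaces converge by Claim \ref{cl:compact}.

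The limit has both symmetries and is at bounded Hausdorff distance from $C_a$. If it were a pair of planes, it would be $C_a$. The boundary values of the translates of $p$ and $q$ would then tend to $0$ locally uniformly, and so would their Poisson integrals. This contradicts the uniform convergence $\sigma\to\sigma_\infty>0$. Hence the convergence is smooth. No component of the limit is a plane, since otherwise $\Theta\le2$ would make the limit a union of parallel planes.

All our functions pass to the limit near $o$, and we keep their names. So does $p_0/y$, which is smooth across $y=0$. Thus \eqref{eq:dp} and \eqref{eq:hopf} hold near $o$, and $p_0/y=\varrho$ at $o$.

Assume first that $y(o)>0$. Since the Gauss map is open and $N_y$ does not change sign, $N_y(o)\ne0$. So $\zeta$ is a coordinate at $o$, and $\varphi(o)=\pi/2+i\beta$ with $\beta\in\R$. The restriction of $\hat p$ to the boundary attains its minimum $0$ at $o$. By \eqref{eq:dp},
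\[
f(o)\sinh\beta=0.
\]
Put $\alpha=(1-\sin\theta)/\cos\theta>0$. The function $\alpha\hat p+\hat q$ vanishes at $o$, and \eqref{eq:dp} gives
\[
\partial_t(\alpha\hat p+\hat q)(o)=f(o)\re(\alpha\cos\varphi+\sin\varphi-1)=f(o)(\cosh\beta-1)=0.
\]
This contradicts \eqref{eq:hopf}, because $\alpha\hat p+\hat q\gtrsim\hat\sigma$.

Assume now that $o$ is a corner. Then $dt=0$ at $o$, and the identity $\hat p=y(p_0/y-\varrho)+\varrho t\cos\theta$ shows that $d\hat p=0$ there. The holomorphic form $(\cos\varphi-\cos\theta)\,d\zeta$ does not vanish at $o$, so $f(o)=0$. The function $f$ is invariant under the rotation by $\pi$ about the $x$-axis, so it vanishes to at least second order. By \eqref{eq:dp}, $\hat\sigma$ vanishes at $o$ to at least third order. A nonzero harmonic function with such a zero changes sign in every sector of angle $\pi/2$. This again contradicts \eqref{eq:hopf}.

{\em Step 5: conclusion.} Since $\hat\sigma_\infty=0$, we have $\varrho>0$, and $\hat p$ and $\hat q$ tend uniformly to $0$. So $p$ and $q$ converge uniformly to constants as $t\to\infty$, and their gradients are $o(1/t)$. It follows that $\varphi-\theta=o(1/t)$, and from \eqref{eq:sigma} that $\sigma-\sigma_\infty=o(1/t)$. Hence $\hat\sigma=o(1/t)$.

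By Harnack's inequality, a positive harmonic function in the half-plane cannot decay this fast. Therefore $\hat p=\hat q=0$, and \eqref{eq:dp} gives $d\zeta=\omega_0/\varrho$. Thus $M$ has the Weierstrass data of Definition \ref{de:def}(a), up to scale, and it is a Scherk surface.
\end{proof}

\section{Proof of the corollary, and further remarks}

\begin{proof}[Proof of Corollary \ref{co:blowup}]
The base points converge to a point where the density is less than some $\Theta_0<3$. By monotonicity, the rescaled surfaces have area ratios at most $\Theta_0+o(1)$ in every fixed ball. They also have bounded curvature. So they converge smoothly to a properly immersed minimal surface in $\R^3$ with $\Theta<3$, counting multiplicity. The component through the origin is not flat. By Theorem \ref{th:main} it is a catenoid or a Scherk surface, and so it has $\Theta=2$. This leaves no room for another component or for higher multiplicity.
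\end{proof}

\begin{remark}
(A) By Theorem \ref{th:main}, a connected, properly immersed minimal surface in $\R^3$ has $\Theta\ge3$ if it has finite positive genus, or unbounded curvature, or no plane of symmetry.

(B) For a periodic surface with the two symmetries of Claim \ref{cl:sym}, the infimum $\varrho$ is attained and no limit is needed in Step 4. The last argument of Section \ref{sec:main} is then a short alternative to the Teichm\"uller theory in \cite{MW}.

(C) The bound $\Theta<3$ is essential to our method. It enters through Claim \ref{cl:compact}, which says that every singular limit is a pair of planes. We do not know whether the tangent cone at infinity is unique when $3\le\Theta<\infty$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} A.~Alarc\'on and F.~J. L\'opez. Generic properties of minimal surfaces. arXiv preprint, December 2024.

\bibitem{Allard} W.~K. Allard. On the first variation of a varifold. {\em Ann. of Math. (2)}, 95:417--491, 1972.

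\bibitem{AA} W.~K. Allard and F.~J. Almgren, Jr. The structure of stationary one dimensional varifolds with positive density. {\em Invent. Math.}, 34:83--97, 1976.

\bibitem{Almgren} F.~J. Almgren, Jr. {\em Almgren's big regularity paper}. World Scientific, 2000.

\bibitem{BM} L.~Boccardo and F.~Murat. Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations. {\em Nonlinear Anal.}, 19:581--597, 1992.

\bibitem{CMM} T.~H. Colding, F.~Mart\'in, and W.~P. Minicozzi II. Minimal surfaces with rapid area growth. arXiv:2605.28504, 2026.

\bibitem{EFM} N.~Edelen, L.~A. Franco Reyna, and P.~Minter. Entire area-minimizing surfaces in $\R^4$ are algebraic. arXiv:2602.02997, 2026.

\bibitem{Gallagher} P.~Gallagher. A criterion for uniqueness of tangent cones at infinity for minimal surfaces. {\em J. Geom. Anal.}, 29:370--377, 2019.

\bibitem{HM} D.~Hoffman and W.~H. Meeks III. The strong halfspace theorem for minimal surfaces. {\em Invent. Math.}, 101:373--377, 1990.

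\bibitem{Hopf} E.~Hopf. On S.~Bernstein's theorem on surfaces $z(x,y)$ of nonpositive curvature. {\em Proc. Amer. Math. Soc.}, 1:80--85, 1950.

\bibitem{KKS} N.~J. Korevaar, R.~Kusner, and B.~Solomon. The structure of complete embedded surfaces with constant mean curvature. {\em J. Differential Geom.}, 30:465--503, 1989.

\bibitem{MP} W.~H. Meeks III and J.~P\'erez. {\em A survey on classical minimal surface theory}. University Lecture Series 60, Amer. Math. Soc., 2012.

\bibitem{MW} W.~H. Meeks III and M.~Wolf. Minimal surfaces with the area growth of two planes: the case of infinite symmetry. {\em J. Amer. Math. Soc.}, 20:441--465, 2007.

\bibitem{Osserman} R.~Osserman. {\em A survey of minimal surfaces}. Dover, second edition, 1986.

\bibitem{RT} H.~Rosenberg and \'E.~Toubiana. Complete minimal surfaces and minimal herissons. {\em J. Differential Geom.}, 28:115--132, 1988.

\bibitem{Schoen} R.~M. Schoen. Uniqueness, symmetry, and embeddedness of minimal surfaces. {\em J. Differential Geom.}, 18:791--809, 1983.

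\bibitem{Simon} L.~Simon. Cylindrical tangent cones and the singular set of minimal submanifolds. {\em J. Differential Geom.}, 38:585--652, 1993.

\bibitem{Traizet} M.~Traizet. Classification of the solutions to an overdetermined elliptic problem in the plane. {\em Geom. Funct. Anal.}, 24:690--720, 2014.

\bibitem{White} B.~White. Currents and flat chains associated to varifolds, with an application to mean curvature flow. {\em Duke Math. J.}, 148:41--62, 2009.

\end{thebibliography}

\end{document}
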